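\documentclass[12pt,a4paper]{amsart}
\usepackage[marginratio=1:1]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\C}{{\mathfrak C}}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\aut}{Aut}
\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{ques}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fct}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem*{clm}{Claim}

\title{On non-forking and $G$-compactness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Extension base, amenable theory, Lascar distance, $G$-compactness}
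\subjclass[2020]{03C45, 43A07}

\begin{document}

\begin{abstract}
We prove that an arbitrary first order theory is $G$-compact over every extension base for forking, and that Lascar strong types over such a set have diameter at most $2$. This bound is optimal. Hrushovski, Krupi\'nski and Pillay obtained $G$-compactness, with the bound $4$, under the strictly stronger assumption of amenability.

We also prove a local version. On any complete type which does not fork over its domain, Lascar and Kim-Pillay strong types agree and have diameter at most $4$; on an amenable type, the diameter is at most $2$. This answers their questions about the local case and about the value of the bound. As an application, $G^{00}_M=G^{000}_M$ for every definable group with a type which is strongly $f$-generic over the model $M$.
\end{abstract}

\maketitle

\section{Introduction}

We study the size of Lascar strong types in an arbitrary complete theory $T$, with monster model $\C$. The {\em Lascar distance} $d_L(a,b)$ over a small set $A$ is the least number of steps needed to pass from $a$ to $b$, where each step preserves the type over some model containing $A$. {\em Lascar strong types} are the classes of the relation of being at finite distance. The theory is {\em $G$-compact over $A$} if they coincide with Kim-Pillay strong types over $A$, for tuples of any length. Equivalently, the Lascar Galois group over $A$ is Hausdorff.

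Following Hrushovski, Krupi\'nski and Pillay \cite{HKP}, a type $p\in S(A)$ is {\em amenable} if it extends to a global $\aut(\C/A)$-invariant Keisler measure, and $T$ is {\em amenable} if all types in $S(\emptyset)$ are. The main theorem of \cite{HKP} says that an amenable theory is $G$-compact over $\emptyset$, with Lascar strong types of diameter at most $4$. The bound $2$ is obtained there when the measures can be chosen $\emptyset$-definable. That paper ends by asking whether the bound $4$ can be lowered in general, and whether the theorem holds for a single amenable type.

A set $A$ is an {\em extension base} if no type in $S(A)$ forks over $A$. An amenable type does not fork over its domain, so $\emptyset$ is an extension base in every amenable theory. The converse fails, since there is a simple theory which is not amenable \cite[Corollary 1.9]{CHKKMPR}. Our main result, proved in Section \ref{section: general}, shows that non-forking alone suffices, and gives the best possible bound.

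\begin{thm}\label{thm: main}
Let $T$ be any theory and $A$ an extension base. Then $T$ is $G$-compact over $A$, and every Lascar strong type over $A$ has diameter at most $2$.
\end{thm}

Example \ref{example: sharp} shows that diameter $2$ occurs in an amenable $\omega$-categorical theory. For a single type, we prove the following.

\begin{thm}\label{thm: local}
Let $T$ be any theory and let $p\in S(A)$ be a type which does not fork over $A$.
\begin{enumerate}
\item On the set of realizations of $p$, Lascar strong types over $A$ coincide with Kim-Pillay strong types over $A$, and each has diameter at most $4$.
\item If $p$ is amenable, each of them has diameter at most $2$.
\end{enumerate}
\end{thm}

Thus the questions from \cite{HKP} have positive answers. Both bounds in Theorem \ref{thm: local} hold even for the larger distance $d_\Theta$, in which one step joins the first two terms of an $A$-indiscernible sequence.

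As far as we know, $G$-compactness over extension bases has so far been established only under tameness assumptions on $T$. It was proved by Kim \cite{Kim} for simple theories, by Hrushovski and Pillay \cite[Corollary 2.10]{HrPi} under NIP, and by Ben Yaacov and Chernikov \cite[Corollary 3.6]{BYC} under NTP$_2$. Dobrowolski, Kim and Ramsey \cite[Corollary 5.9]{DKR} proved it for NSOP$_1$ theories in which all sets are extension bases. Theorem \ref{thm: main} contains all these $G$-compactness statements. Under NTP$_2$, the bound $2$ is also known for $d_\Theta$, by work of Simon and Ben Yaacov \cite[Theorem 2.4]{Sim}. For that distance, in an arbitrary theory and without a measure, we obtain only the bound $4$.

Let us comment on the proofs. The general theorem of \cite{HKP} rests on a stabilizer theorem of Massicot-Wagner type, which we do not use. Our starting point is the independence theorem of \cite[Theorem 3.3]{BYC}. Its proof moves a parameter along a Lascar path, using the chain condition (the S1 property of \cite{Hr}) to preserve independence at each step. The null ideal of an invariant measure has this property. In Section \ref{section: measures}, we prove Theorem \ref{thm: local}(2) by adapting to this ideal the argument of \cite{BYC} and the self-amalgamation idea of \cite{Sim}.

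For forking in an arbitrary theory the chain condition fails, and only one step of that argument survives. The new point, in Section \ref{section: general}, is that one step is enough. Applied at both ends of a path of length $2$, it lets us reroute the path so that the second edge is witnessed by a prescribed independent model. This edge can then absorb any further edge witnessed by the same model, and such edges generate Lascar equivalence. Section \ref{section: general} does not depend on Section \ref{section: measures}.

\section{Preliminaries on $G$-compactness and forking}\label{section: preliminaries}

We refer to \cite{LaPi} and \cite{CLPZ} for strong types, and to \cite[Section 2]{ChKa} for forking in arbitrary theories.

The model $\C$ is $\kappa$-saturated and strongly $\kappa$-homogeneous for a large strong limit cardinal $\kappa$, and ``small'' means ``of size less than $\kappa$''. Letters $a,b,c,\dots$ denote small, possibly infinite, tuples from $\C$, and $x,y$ denote small tuples of variables. After adding constants for $A$ to the language, we may and do assume that $A=\emptyset$.

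Thus $d_L(a,b)\le n$ means that there are tuples $a=a_0,\dots,a_n=b$ and small models $M_i\prec\C$ with $a_i\equiv_{M_i}a_{i+1}$ for $i<n$. We write $a\,E_L\,b$ if $d_L(a,b)$ is finite. This is a bounded, invariant equivalence relation. Composing automorphisms over the $M_i$, we see that if $a\,E_L\,b$, then for every $c$ there is $c'$ with $ac\,E_L\,bc'$. The finest bounded equivalence relation which is type-definable over $\emptyset$ is denoted by $E_{KP}$, and its classes are the Kim-Pillay strong types.

We write $\Theta(a,b)$ if $a,b$ are the first two terms of an infinite indiscernible sequence. This relation is symmetric, and $d_\Theta$ is the associated graph distance.

\begin{fct}[{\cite[Lemma 4.18]{LaPi}}]\label{fact: KP}
For $p\in S(\emptyset)$, the restriction of $E_{KP}$ to $p(\C)$ is the finest bounded equivalence relation on $p(\C)$ which is type-definable over $\emptyset$. In particular, if the restriction of $E_L$ to $p(\C)$ is type-definable over $\emptyset$, then $E_L$ and $E_{KP}$ agree on $p(\C)$.
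\end{fct}

By Ramsey's theorem and compactness, for any sequence $(a_i)_{i<\omega}$ there is an indiscernible sequence whose increasing subtuples satisfy every formula which is true of all increasing subtuples of $(a_i)_{i<\omega}$. We say that it is obtained by {\em extraction}.

We write $c\ind B$ if $\tp(c/B)$ does not fork over $\emptyset$. This relation is invariant under automorphisms, monotone, and of finite character on both sides. It need not be symmetric. We will use the following standard properties.

\begin{fct}\label{fact: forking}
In any theory:
\begin{enumerate}
\item (Extension) If $c\ind B$ and $B'\supseteq B$ is small, then there is $c'\equiv_B c$ with $c'\ind B'$.
\item (Non-dividing) If $c\ind b$ and $(b_i)_{i<\omega}$ is indiscernible with $b_0\equiv b$, then there is $c'$ such that $c'b_i\equiv cb$ for all $i$.
\item (Left transitivity) If $c\ind B$ and $c'\ind Bc$, then $cc'\ind B$.
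\item If $p\in S(\emptyset)$ does not fork over $\emptyset$, then it has a {\em Morley sequence}, i.e. an indiscernible sequence $(a_i)_{i<\omega}$ of realizations with $a_i\ind a_{<i}$ for all $i$.
\end{enumerate}
\end{fct}

\section{Common tails: definitions and basic results}\label{section: tails}

It is convenient to work with a relation slightly weaker than having the same type over a model. Concatenation of sequences is denoted by $+$.

\begin{dfn}
Tuples $a$ and $b$ have a {\em common tail} if there is a sequence $I$ of length $\omega$ such that both $a+I$ and $b+I$ are indiscernible.
\end{dfn}

\begin{rem}\label{remark: distances}
Each of the following conditions implies the next one:
\begin{enumerate}
\item $\Theta(a,b)$;
\item $d_L(a,b)\le 1$;
\item $a$ and $b$ have a common tail;
\item $d_\Theta(a,b)\le 2$.
\end{enumerate}
In particular, $d_L\le d_\Theta\le 2d_L$, and $E_L$ is the transitive closure of $\Theta$.
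\end{rem}

\begin{proof}
This is well known. Any indiscernible sequence is indiscernible over some model, which gives $(1)\to(2)$. If $a\equiv_M b$, take a global coheir $q$ of $\tp(a/M)$ and choose $b_i\models q|_{Mabb_{<i}}$ for $i<\omega$. Then $(b_i)_{i<\omega}$ is a common tail. Finally, the first term of a common tail is $\Theta$-related to both $a$ and $b$.
\end{proof}

The next example shows that the bound $2$ in Theorems \ref{thm: main} and \ref{thm: local}(2) is optimal. It also shows that (3) does not imply (2) above.

\begin{ex}\label{example: sharp}
Consider the class of finite structures with two sorts $P$ and $Q$, a fixed point free involution $x\mapsto -x$ of $P$, and a relation $R\subseteq Q\times P$ satisfying $R(y,x)\leftrightarrow\neg R(y,-x)$. Let $T$ be the theory of its Fra\"iss\'e limit. Then $T$ is amenable, and $d_L(a,-a)=2$ for every $a\in P(\C)$.
\end{ex}

\begin{proof}
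The relation $R$ amounts to an arbitrary choice of one element of $\{x,-x\}$ for each $y\in Q$ and each pair $\{x,-x\}$. Hence the class has disjoint amalgamation. It is uniformly locally finite, so $T$ is $\omega$-categorical and eliminates quantifiers.

Let $B$ be a finite structure from the class, taken disjoint from $\C$. Make $B\cup\C$ into a structure by settling all the missing choices with independent fair coins. By quantifier elimination, every outcome determines a global type extending the type of $B$. The distribution of this random type is an $\aut(\C)$-invariant Keisler measure. So all types over $\emptyset$ in finitely many variables are amenable, and $T$ is amenable by compactness.

Every model contains an element of $Q$, which distinguishes $a$ from $-a$. So $d_L(a,-a)>1$. On the other hand, any sequence of elements taken from distinct pairs $\{x,-x\}$, all different from $\{a,-a\}$, is a common tail of $a$ and $-a$. So $d_L(a,-a)\le 2$.
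\end{proof}

The following lemma will be used in both of the remaining sections. It is a variant of \cite[Lemma 3.2]{BYC}, which deals with $\Theta$-related tuples.

\begin{lem}\label{lemma: shift}
Assume that $a$ and $a'$ have a common tail and that $c\ind aa'$. Then there is an indiscernible sequence $(b_ic_i)_{i<\omega}$ such that $b_0c_0\equiv ac$ and $b_1c_0\equiv a'c$.
\end{lem}

\begin{proof}
Let $I=(v_i)_{i<\omega}$ be a common tail. Then $aI\equiv a'I\equiv v_iv_{>i}$ for every $i$. Choose $u_i$ so that $u_iv_iv_{>i}\equiv aa'I$. We get
\[
(*)\qquad u_iv_i\equiv aa'\quad\text{and}\quad u_i\equiv_{v_{>i}}v_i\qquad\text{for all } i<\omega.
\]
Condition $(*)$ says that certain formulas hold of all increasing subtuples of $(u_iv_i)_{i<\omega}$. So, by extraction, we may assume that $(u_iv_i)_{i<\omega}$ is indiscernible and satisfies $(*)$.

As $c\ind aa'$, Fact \ref{fact: forking}(2) gives $c'$ with $c'u_iv_i\equiv caa'$ for all $i$. By $(*)$, there is $\sigma_i\in\aut(\C/v_{>i})$ with $\sigma_i(u_i)=v_i$. Put $c'_i:=\sigma_i(c')$. Then, whenever $i<j$,
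\[
v_ic'_i\equiv u_ic'\equiv ac\qquad\text{and}\qquad v_jc'_i\equiv v_jc'\equiv a'c.
\]
A sequence extracted from $(v_ic'_i)_{i<\omega}$ is as required.
\end{proof}

\section{Non-forking implies $G$-compactness: the case of amenable types}\label{section: measures}

In this section we prove Theorem \ref{thm: local}(2), in the following stronger form.

\begin{thm}\label{thm: amenable}
Let $p\in S(\emptyset)$ be amenable. If $a,b\models p$ and $a\,E_L\,b$, then $d_\Theta(a,b)\le 2$.
\end{thm}

Fix a global $\aut(\C)$-invariant Keisler measure $\mu$ extending $p(x)$. A partial type in the variables $x$ is {\em wide} if every formula implied by it has positive measure. A wide partial type is consistent with the negations of all null formulas, so it extends to a wide global type. Every wide complete type extends $p$. It also does not fork over $\emptyset$, because formulas which fork over $\emptyset$ are null (see \cite[Fact 1.2]{CHKKMPR}).

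We first recall the chain condition for $\mu$.

\begin{lem}\label{lemma: S1}
Let $\pi(x,y)$ be a partial type over $\emptyset$ such that $\pi(x,b)$ is wide.
\begin{enumerate}
\item If $(b_k)_{k<\omega}$ is indiscernible and $b_0\equiv b$, then $\pi(x,b_0)\cup\pi(x,b_1)$ is wide.
\item If $\lambda=(2^{|T|+|x|+|y|})^+$ and $b_k\equiv b$ for all $k<\lambda$, then $\pi(x,b_k)\cup\pi(x,b_l)$ is wide for some $k<l$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $\pi$ is closed under conjunction. If the conclusion fails, there are a formula $\varphi\in\pi$ and an infinite set $K$ of indices such that $\mu(\varphi(x,b_k)\wedge\varphi(x,b_l))=0$ for all distinct $k,l\in K$. In (1) this follows from invariance of $\mu$, and in (2) from the Erd\H{o}s-Rado theorem. This is impossible, as all the formulas $\varphi(x,b_k)$ have the same positive measure.
\end{proof}

The next lemma is the analogue of \cite[Theorem 3.3]{BYC}, with the same proof.

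\begin{lem}\label{lemma: wide amalgamation}
Let $\pi(x,y)$ and $\rho(x,z)$ be partial types over $\emptyset$. Assume that $a\,E_L\,a'$ and $c\ind aa'$. If $\pi(x,a)\cup\rho(x,c)$ is wide, then so is $\pi(x,a')\cup\rho(x,c)$.
\end{lem}

\begin{proof}
Choose $a=a_0,\dots,a_n=a'$ so that consecutive terms have a common tail. By extension, after moving this sequence by an automorphism over $aa'$, we may assume that $c\ind a_0\dots a_n$. So, by induction, it is enough to treat the case $n=1$.

Let $(b_ic_i)_{i<\omega}$ be given by Lemma \ref{lemma: shift}. Lemma \ref{lemma: S1}(1), applied to $\pi\cup\rho$, shows that $\pi(x,b_1)\cup\rho(x,c_0)$ is wide. Since $b_1c_0\equiv a'c$, we are done.
\end{proof}

\begin{prop}\label{proposition: wide pairs}
If $a\,E_L\,c$ and $\tp(c/a)$ is wide, then $\Theta(a,c)$.
\end{prop}

\begin{proof}
Let $s(y,x):=\tp(a,c)$. We will construct $(a_n)_{n<\omega}$ so that $s(a_i,a_j)$ holds for all $i<j$ and $\bigcup_{i\le n}s(a_i,x)$ is wide for all $n$. Extraction then gives an indiscernible sequence whose first two terms realize $s$, which suffices.

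Put $a_0:=a$. Assume that $\bar a=(a_0,\dots,a_n)$ has been constructed. Write $\pi(x,\bar a):=\bigcup_{i\le n}s(a_i,x)$, and let $q$ be a wide global type containing it. Every realization of $s(a_0,x)$ is $E_L$-equivalent to $a_0$. Hence, for $\lambda$ as in Lemma \ref{lemma: S1}(2), we can recursively choose tuples $\bar a^k=(a^k_0,\dots,a^k_n)$, $k<\lambda$, such that
\[
a^k_0\models q|_{\bar a\bar a^{<k}}\qquad\text{and}\qquad \bar a^k\,E_L\,\bar a.
\]
For some $k<l$, the type $\pi(x,\bar a^k)\cup\pi(x,\bar a^l)$ is wide. Put $a_{n+1}:=a^l_0$. Then $\pi(x,\bar a^k)\cup s(a_{n+1},x)$ is wide, and $a_{n+1}\ind\bar a\bar a^k$. By Lemma \ref{lemma: wide amalgamation}, $\pi(x,\bar a)\cup s(a_{n+1},x)$ is wide. As $a_{n+1}\models\pi(x,\bar a)$, the construction goes through.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: amenable}]
Take a wide global type $q$ and a small model $M$. Moving both by an automorphism which sends a realization of $q|_M$ to $a$, we may assume that $a\models q|_M$. Let $c\models q|_{Mab}$. Then $c$ is $E_L$-equivalent to $a$, and so also to $b$. Proposition \ref{proposition: wide pairs} gives $\Theta(a,c)$ and $\Theta(b,c)$.
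\end{proof}

\section{Non-forking implies $G$-compactness: the general case}\label{section: general}

We now prove Theorems \ref{thm: main} and \ref{thm: local}(1). By Remark \ref{remark: distances}, both are contained in the following statement.

\begin{thm}\label{thm: precise}
Assume that $p\in S(\emptyset)$ does not fork over $\emptyset$. Then $E_L$ and $E_{KP}$ agree on $p(\C)$. Moreover, the following hold for all $a,b\models p$ with $a\,E_L\,b$.
\begin{enumerate}
\item Some $w$ has a common tail with $a$ and a common tail with $b$. In particular, $d_\Theta(a,b)\le 4$.
\item If $\emptyset$ is an extension base, then $d_L(a,b)\le 2$.
\end{enumerate}
\end{thm}

Without the chain condition, the following is what remains of Lemma \ref{lemma: wide amalgamation}. Its conclusion asserts no independence, so it cannot simply be iterated along a path.

\begin{lem}\label{lemma: amalgamation}
Assume that $a$ and $a'$ have a common tail, $c\ind aa'$, and $e\ind ac$. Then there is $u$ such that $u\equiv_e a$ and $u\equiv_c a'$.
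\end{lem}

\begin{proof}
By Lemma \ref{lemma: shift}, there is an indiscernible sequence $(b_ic_i)_{i<\omega}$ with $b_0c_0\equiv ac$ and $b_1c_0\equiv a'c$. As $e\ind ac$, Fact \ref{fact: forking}(2) gives $e'$ with $e'b_ic_i\equiv eac$ for all $i$. Take $\sigma\in\aut(\C)$ mapping $e'b_0c_0$ to $eac$, and put $u:=\sigma(b_1)$. Then $ue\equiv b_1e'\equiv ae$ and $uc\equiv b_1c_0\equiv a'c$.
\end{proof}

The next definition lets us treat both parts of Theorem \ref{thm: precise} at once. The variables $y$ will stand for an indiscernible sequence in part (1), and for a model in part (2).

\begin{dfn}\label{definition: anchor}
An {\em anchor} for $p(x)\in S(\emptyset)$ is a complete type $r(x,y)$ over $\emptyset$ which extends $p(x)$ and has the following properties.
\begin{enumerate}
\item[(i)] There are $\alpha_0,\alpha_1,\gamma$ such that $\alpha_1\ind\alpha_0$, $\gamma\ind\alpha_0\alpha_1$, and both $r(\alpha_0,\gamma)$ and $r(\alpha_1,\gamma)$ hold.
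\item[(ii)] Whenever $r(a,c)$ and $r(b,c)$ hold, $a$ and $b$ have a common tail.
\end{enumerate}
We write $a\sim_r b$ if $r(a,c)$ and $r(b,c)$ hold for some $c$.
\end{dfn}

The relation $\sim_r$ on $p(\C)$ is reflexive, symmetric, and type-definable over $\emptyset$. By (ii), it is contained in $E_L$.

\begin{lem}\label{lemma: anchors exist}
Assume that $p\in S(\emptyset)$ does not fork over $\emptyset$.
\begin{enumerate}
\item There is an anchor for $p$.
\item If $\emptyset$ is an extension base, there is an anchor $r$ for $p$ such that $a\sim_r b$ implies $d_L(a,b)\le 1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $(\alpha_i)_{i<\omega}$ be a Morley sequence in $p$. Put $\gamma:=(\alpha_i)_{i\ge 2}$ and $r:=\tp(\alpha_0,\gamma)=\tp(\alpha_1,\gamma)$. By left transitivity and induction, $\alpha_2\dots\alpha_n\ind\alpha_0\alpha_1$ for every $n\geq 2$. So $\gamma\ind\alpha_0\alpha_1$ by finite character, and (i) holds. Since $r(a,c)$ implies that $a+c$ is indiscernible, (ii) holds as well.

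(2) Let $\lambda:=(2^{|T|+|x|})^+$. By extension, choose realizations $a_i$ of $p$ with $a_i\ind a_{<i}$, for $i<\lambda$. Let $\gamma$ enumerate a model of size at most $|T|$. As $\emptyset$ is an extension base, $\tp(\gamma)$ does not fork over $\emptyset$. So, by extension, we may assume that $\gamma\ind (a_i)_{i<\lambda}$.

There are fewer than $\lambda$ types in the variables $x$ over $\gamma$, so $a_i\equiv_\gamma a_j$ for some $i<j$. Then $\alpha_0:=a_i$, $\alpha_1:=a_j$ and $\gamma$ witness (i) for $r:=\tp(a_i,\gamma)$. If $r(a,c)$ and $r(b,c)$ hold, then $c$ enumerates a model and $a\equiv_c b$. Thus $d_L(a,b)\le 1$, and (ii) follows from Remark \ref{remark: distances}.
\end{proof}

We come to the main step. The last paragraph of its proof is a form of the observation from \cite[Section 3]{BYC} that, on a type which does not fork over its domain, $E_L$ is generated by the pairs beginning Morley sequences.

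\begin{prop}\label{proposition: two steps}
Let $r$ be an anchor for $p$. If $a,b\models p$ and $a\,E_L\,b$, then there is $w$ with $a\sim_r w\sim_r b$.
\end{prop}

\begin{proof}
Take $\alpha_0,\alpha_1,\gamma$ as in Definition \ref{definition: anchor}(i), and put $s:=\tp(\alpha_0,\alpha_1)$. Fix $a\models p$, and let
\[
Y:=\{b\in p(\C): a\sim_r w\sim_r b\text{ for some }w\}.
\]
Clearly $a\in Y$. We have to show that $Y$ contains the $E_L$-class of $a$.

\begin{clm}
If $b\in Y$, and either $s(b,b')$ or $s(b',b)$ holds, then $b'\in Y$.
\end{clm}

\begin{proof}[Proof of the claim]
Take $w$ with $a\sim_r w\sim_r b$. By Definition \ref{definition: anchor}(ii), each of $a$ and $b$ has a common tail with $w$.

Since $w\equiv\alpha_0$ and $\gamma\ind\alpha_0$, there is $c$ with $r(w,c)$ and $c\ind w$. By extension, we can arrange that
\[
r(w,c)\qquad\text{and}\qquad c\ind awb.
\]
One of the pairs $(b,b')$ and $(b',b)$ has the same type as $(\alpha_0,\alpha_1)$. Hence there is $e$ with $r(b,e)$, $r(b',e)$ and $e\ind bb'$. By extension again, we can arrange that
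\[
r(b,e),\qquad r(b',e),\qquad\text{and}\qquad e\ind abb'c.
\]
Apply Lemma \ref{lemma: amalgamation} with these $c$ and $e$, first to the pair $(a,w)$ and then to the pair $(b,w)$. We obtain $u$ and $v$ such that
\[
a\equiv_e u\equiv_c w\equiv_c v\equiv_e b.
\]
In particular, $r(u,c)$ and $r(v,c)$ hold, so $u\sim_r v$.

Take $\tau\in\aut(\C/e)$ with $\tau(u)=a$, and put $w':=\tau(v)$. By invariance of $\sim_r$, we have $a\sim_r w'$. Also $w'\equiv_e v\equiv_e b$, so $r(w',e)$ holds. Together with $r(b',e)$, this gives $w'\sim_r b'$. Hence $b'\in Y$.
\end{proof}

Now let $(b_i)_{i<\omega}$ be any indiscernible sequence with $b_0\in Y$. Since $\alpha_1\ind\alpha_0$ and $b_0\equiv\alpha_0$, Fact \ref{fact: forking}(2) gives $d$ such that $s(b_i,d)$ holds for all $i$. By the claim, $d\in Y$, and by the claim again, $b_1\in Y$. So $Y$ is closed under $\Theta$, and therefore under $E_L$.
\end{proof}

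\begin{proof}[Proof of Theorem \ref{thm: precise}]
Let $r$ be an anchor for $p$, given by Lemma \ref{lemma: anchors exist}(1). By Proposition \ref{proposition: two steps}, the restriction of $E_L$ to $p(\C)$ equals the composition of $\sim_r$ with itself. So it is type-definable over $\emptyset$, and it agrees with $E_{KP}$ by Fact \ref{fact: KP}. Part (1) follows from Definition \ref{definition: anchor}(ii) and Remark \ref{remark: distances}. For part (2), apply Proposition \ref{proposition: two steps} to the anchor from Lemma \ref{lemma: anchors exist}(2).
\end{proof}

A type over $A$ never divides over $A$. So Theorem \ref{thm: main} has the following consequence.

\begin{cor}
If forking and dividing over $A$ coincide for complete types, then $T$ is $G$-compact over $A$. If some Lascar strong type over $A$ has diameter greater than $2$, then some consistent formula with parameters in $A$ forks over $A$.
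\end{cor}

We next give the application to groups. Let $G$ be a group definable over a small model $M$. Recall that $G^{00}_M$ is the smallest subgroup of bounded index which is type-definable over $M$, and $G^{000}_M$ is the smallest one which is invariant over $M$. The latter is generated by the symmetric, $M$-type-definable set
\[
X_M:=\{a^{-1}b: a,b\in G(\C),\ a\equiv_M b\}.
\]
A type $q\in S_G(\C)$ is {\em strongly $f$-generic over $M$} if no left translate of $q$ forks over $M$. The equality $G^{00}_M=G^{000}_M$ is known for definably amenable groups \cite{KrPi}, and for groups with a strongly $f$-generic type under NIP \cite{HrPi} or NTP$_2$ \cite{MOS}.

\begin{cor}\label{corollary: groups}
In any theory, if $G$ has a type which is strongly $f$-generic over $M$, then $G^{00}_M=G^{000}_M=X_M\cdot X_M$.
\end{cor}

\begin{proof}
Add constants for $M$, and let $q$ be strongly $f$-generic. We use the standard affine sort construction. Let $\C':=(\C,P)$, where $P$ is a copy of $G(\C)$ whose only structure is the action of $G(\C)$ by right multiplication. This is a monster model of its theory $T'$. We identify $P$ with $G(\C)$ as a set; the two then have the same subsets definable with parameters. The map $P^2\to G(\C)$ given by $(h,x)\mapsto h^{-1}x$ is $\emptyset$-definable in $\C'$. Automorphisms of $\C$ act on $\C'$. So do left translations of $P$, extended by the identity on $\C$. Finally, $N:=(M,G(M))\prec\C'$.

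We first check that $\emptyset$ is an extension base in $T'$. Regard $q$ as a global type $q'$ in the sort $P$. Each definable set in $q'$ is defined by $\varphi(h_0^{-1}x,b)$ for some $\varphi(x,b)\in q$, where $h_0\in P$ is the copy of the identity. Suppose that this set divides over $\emptyset$. Then there are $h_i\in P$ and $b_i\equiv b$ such that $\{\varphi(h_i^{-1}x,b_i):i<\omega\}$ is $k$-inconsistent for some $k$. View the $h_i$ as elements of $G(\C)$, apply extraction in $T$, and then an automorphism of $\C$. We get a sequence $(g_ib'_i)_{i<\omega}$, indiscernible in $T$, such that $b'_0=b$ and $\{\varphi(g_i^{-1}x,b'_i):i<\omega\}$ is $k$-inconsistent. Thus $g_0q$ divides over $\emptyset$, a contradiction.

So $q'$ does not divide over $\emptyset$, and, being global, it does not fork over $\emptyset$. All elements of $P$ have the same type, so $\tp(h_0)$ does not fork over $\emptyset$. Neither does $\tp(N)$, as $N$ is contained in the definable closure of $h_0$. Every consistent formula over $\emptyset$ is realized in $N$, so $\emptyset$ is an extension base.

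Next we show that, for $u,v\in P$, we have $d_L(u,v)\le 1$ if and only if $u^{-1}v\in X_M$. If $u\equiv_{N'}v$ for a model $N'$, pick $h\in P(N')$. Then $h^{-1}u\equiv_M h^{-1}v$, so $u^{-1}v\in X_M$. Conversely, suppose that $u^{-1}v=a^{-1}b$ with $a\equiv_M b$. As elements of $P$, $a$ and $b$ have the same type over $N$, and left translation by $ua^{-1}$ maps $(a,b)$ to $(u,v)$. So $d_L(u,v)\le 1$.

It follows that $d_L(h_0,h_0g)\le n$ if and only if $g\in X_M^n$. By Theorem \ref{thm: main} applied to $T'$, we get $G^{000}_M=\bigcup_n X_M^n=X_M^2$. This group is type-definable over $M$, so it equals $G^{00}_M$.
\end{proof}

The bounds in Theorems \ref{thm: main} and \ref{thm: local}(2) are optimal by Example \ref{example: sharp}. We do not know whether the bound $4$ in Theorem \ref{thm: local}(1) is. The loss comes from the fact that tuples with a common tail may be at Lascar distance $2$.

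\begin{ques}
Assume that $p\in S(\emptyset)$ does not fork over $\emptyset$, and let $a,b$ be $E_L$-equivalent realizations of $p$. Must $d_L(a,b)\le 2$, even if $\emptyset$ is not an extension base? Must $d_\Theta(a,b)\le 2$?
\end{ques}

\begin{thebibliography}{99}

\bibitem{BYC} I. Ben Yaacov, A. Chernikov, {\em An independence theorem for NTP$_2$ theories}, J. Symb. Log. 79 (2014); arXiv:1207.0289.

\bibitem{CLPZ} E. Casanovas, D. Lascar, A. Pillay, M. Ziegler, {\em Galois groups of first order theories}, J. Math. Log. 1 (2001).

\bibitem{CHKKMPR} A. Chernikov, E. Hrushovski, A. Kruckman, K. Krupi\'nski, S. Moconja, A. Pillay, N. Ramsey, {\em Invariant measures in simple and in small theories}, J. Math. Log. 23 (2023); arXiv:2105.07281.

\bibitem{ChKa} A. Chernikov, I. Kaplan, {\em Forking and dividing in NTP$_2$ theories}, J. Symb. Log. 77 (2012); arXiv:0906.2806.

\bibitem{DKR} J. Dobrowolski, B. Kim, N. Ramsey, {\em Independence over arbitrary sets in NSOP$_1$ theories}, Ann. Pure Appl. Logic 173 (2022); arXiv:1909.08368.

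\bibitem{Hr} E. Hrushovski, {\em Stable group theory and approximate subgroups}, J. Amer. Math. Soc. 25 (2012).

\bibitem{HKP} E. Hrushovski, K. Krupi\'nski, A. Pillay, {\em On first order amenability}, arXiv:2004.08306.

\bibitem{HrPi} E. Hrushovski, A. Pillay, {\em On NIP and invariant measures}, J. Eur. Math. Soc. 13 (2011); arXiv:0710.2330.

\bibitem{Kim} B. Kim, {\em A note on Lascar strong types in simple theories}, J. Symb. Log. 63 (1998); arXiv:math/9608216.

\bibitem{KrPi} K. Krupi\'nski, A. Pillay, {\em Amenability, definable groups, and automorphism groups}, Adv. Math. 345 (2019); arXiv:1612.07560.

\bibitem{LaPi} D. Lascar, A. Pillay, {\em Hyperimaginaries and automorphism groups}, J. Symb. Log. 66 (2001).

\bibitem{MOS} S. Montenegro, A. Onshuus, P. Simon, {\em Stabilizers, NTP$_2$ groups with f-generics, and PRC fields}, J. Inst. Math. Jussieu 19 (2020).

\bibitem{Sim} P. Simon, {\em On amalgamation in NTP$_2$ theories and generically simple generics}, Notre Dame J. Form. Log. 61 (2020); arXiv:1708.00182.

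\end{thebibliography}

\end{document}
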